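\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\TT}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\rG}{\mathrm G}
\newcommand{\et}{\mathrm{\acute et}}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
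\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title[The Mumford--Tate conjecture for cohomology of K3 type]{The Mumford--Tate Conjecture, Semisimplicity and Purity for Cohomology of K3 Type in Any Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a finitely generated field of characteristic zero such that $H^{2k}(X)$ is of K3 type. We prove the Mumford--Tate conjecture and Galois semisimplicity in degree $2k$ when $X$ belongs to a family with nonconstant periods, apart from one explicit type of monodromy. The result applies to every fiber, and no Hodge class is assumed to be algebraic. Over $p$-adic fields we deduce Frobenius semisimplicity and the weight--monodromy conjecture. We prove the same statements for all Calabi--Yau threefolds with $h^{2,1}\geq2$ whose Yukawa coupling vanishes identically.
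\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Mumford--Tate conjecture beyond degree two}
Let $X$ be a smooth projective variety over a finitely generated field $F\subset\C$. Write $\rG_{\ell,i}(X)$ for the Zariski closure of the image of $G_F$ in $\GL(H^i_\et(X_{\overline F},\Q_\ell))$, and $\MT_i(X)$ for the Mumford--Tate group of $H^i(X(\C),\Q)$. The Mumford--Tate conjecture in degree $i$ is the equality
\[
\rG_{\ell,i}(X)^\circ=\MT_i(X)_{\Q_\ell}\qquad\text{for all }\ell.
\]
It implies that Hodge classes are Tate classes and that the Galois action is semisimple. Both consequences are open in general.

We say that $H^{2k}(X)$ is \emph{of K3 type} if $h^{k+1,k-1}=1$ and $h^{k+j,k-j}=0$ for $j\geq2$. In degree two, the conjecture was proved by Tankeev \cite{Tan} for K3 surfaces and by Andr\'e \cite{And96} for hyper-K\"ahler varieties with $b_2\geq4$. Moonen \cite{Moo} proved it for all fibers of any family with $h^{2,0}=1$ and nonconstant period map. Cohomology of K3 type also occurs in higher degrees, notably on many Fano varieties \cite{FM}. There, Andr\'e's method applies to families such as cubic fourfolds, in which the period map is dominant and the constant classes are known to be algebraic.

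The difficulty in higher degree is the absence of the Lefschetz $(1,1)$-theorem. Even the Hodge classes that persist over the whole family are not known to be algebraic. Tang--Zou \cite{TZ} and Ito--Zou \cite{IZ} recently overcame a difficulty of this kind for the higher cohomology of hyper-K\"ahler varieties, using the Looijenga--Lunts--Verbitsky algebra. We treat arbitrary varieties, for which no such symmetry is available.

Let $f\colon\cX\to S$ be a smooth projective morphism to a smooth connected complex variety, whose fibers have $H^{2k}$ of K3 type. Let $T$ be the orthogonal complement of the Hodge classes in $H^{2k}$ of a very general fiber. The endomorphism algebra $E$ of the Hodge structure $T$ is a totally real or CM field \cite{Zar}. Let $E_0$ be its maximal totally real subfield.

\begin{defn}\label{def:adm}
The family $f$ is \emph{admissible in degree $2k$} if its period map in that degree is nonconstant and at least one of the following conditions holds:
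\begin{enumerate}
\item[(a)] the differential of the period map has rank at least $2$ at some point;
\item[(b)] $\dim_{E_0}T\neq4$, which is automatic when $4\nmid\dim_\Q T$;
\item[(c)] the Hodge conjecture holds in degree $2k$ for the fibers of $f$.
\end{enumerate}
A variety $X$ over a subfield of $\C$ is \emph{admissible in degree $2k$} if $X_\C$ is a fiber of such a family.
\end{defn}

\begin{mainthm}[Theorem~\ref{thm:MT}]\label{A}
Let $X$ be a smooth projective variety over a finitely generated field $F\subset\C$ which is admissible in degree $2k$. Then the Mumford--Tate conjecture holds for $X$ in degree $2k$, and $H^{2k}_\et(X_{\overline F},\Q_\ell)$ is a semisimple representation of $G_F$ for every $\ell$.
\end{mainthm}

The fiber $X_\C$ is arbitrary. For instance, it may be defined over a number field or have complex multiplication. For $k=1$, condition (c) always holds, and the statement is Moonen's theorem. Under (a) or (b), nothing is assumed about algebraic cycles. We deduce the Mumford--Tate conjecture for the total cohomology of products of such varieties, under the natural hypothesis on the other degrees (Corollary~\ref{cor:total}). We also obtain the Tate conjecture for uniruled fourfolds with $h^{3,1}=1$ and nonconstant periods (Corollary~\ref{cor:tate}).

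Two cases are not settled here. We prove nothing when the periods cannot be varied. Among families with nonconstant periods, we leave open those for which (a), (b) and (c) all fail. Example~\ref{ex:mazur} shows that this second case contains an instance of Mazur's question on intermediate Jacobians.

The proof separates the constant Hodge classes from the moving part. The Hodge polygon leaves room for nonzero Frobenius slopes on only one of the two, and infinite monodromy forces these slopes to occur on the moving part. Hence an open subgroup of $G_F$ acts unipotently on the constant classes. A theorem of Ito and Zou then shows that the action is finite. We compare the moving part with its Kuga--Satake model, following Deligne \cite{Del72}. Under (a) or (b), the two Galois actions differ by a character, and a count of Hodge--Tate weights shows that this character has finite order.

\subsection{Purity and Calabi--Yau threefolds}
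The comparison with an abelian variety also controls the local Galois representations.

\begin{mainthm}[Theorem~\ref{thm:local}]\label{B}
Let $X$ be a smooth projective variety over a finite extension $K$ of $\Q_p$. Suppose that $X$ is admissible in degree $2k$ for some embedding $K\hookrightarrow\C$. For every $\ell$, including $\ell=p$, the Weil--Deligne representation of $H^{2k}_\et(X_{\overline K},\Q_\ell)$ is Frobenius semisimple and satisfies the weight--monodromy conjecture.
\end{mainthm}

A similar count of weights applies in degree three. By a \emph{Calabi--Yau threefold} we mean a smooth projective threefold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Families of such threefolds whose periods lie in a complex ball were constructed by Rohde \cite{Roh}. The following result does not depend on any construction.

\begin{mainthm}[Theorem~\ref{thm:CY}]\label{C}
Let $X$ be a Calabi--Yau threefold with $h^{2,1}\geq2$ whose Yukawa coupling vanishes identically on the Kuranishi space of $X_\C$. Then the conclusions of Theorems~\ref{A} and~\ref{B} hold for $X$ in every degree, over finitely generated fields and over $p$-adic fields respectively.
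\end{mainthm}

\subsection*{Outline}
Section~\ref{sec:prelim} collects two finiteness criteria and the facts about abelian motives that we need. Section~\ref{sec:fixed} treats the constant Hodge classes. Section~\ref{sec:moving} treats the moving part and proves Theorems~\ref{A} and~\ref{B}. Section~\ref{sec:CY} proves Theorem~\ref{C}.

\subsection*{Notation and conventions}
Finitely generated fields are subfields of $\C$, and their algebraic closures are taken in $\C$. A \emph{realization} over $F$ is a polarizable $\Q$-Hodge structure $V$ with a continuous action of $G_F$ on $V_\ell=V\otimes\Q_\ell$ for each $\ell$. The cohomology of a smooth projective variety is a realization by Artin's comparison theorem. We write $\MT(V)$ for the Mumford--Tate group and $\rG_\ell(V)$ for the Zariski closure of the Galois image. We say that $V$ \emph{satisfies the Mumford--Tate conjecture} if $\rG_\ell(V)^\circ=\MT(V)_{\Q_\ell}$ for all $\ell$.

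If $F'/F$ is finitely generated, then $G_{F'}\to G_F$ has open image. Thus $\rG_\ell(V)^\circ$ and the semisimplicity of $V_\ell$ are unchanged when $F$ is replaced by $F'$.

\section{Galois representations and abelian motives}\label{sec:prelim}

\subsection{Two finiteness criteria}\label{ss:finite}
We pass to number fields by Serre's specialization theorem \cite[\S10.6]{SerMW}. Let $B$ be a smooth connected variety over $\Q$, and let $\rho$ be an $\ell$-adic representation of $\pi_1(B)$. Then $B$ has a closed point whose decomposition group has the same image under $\rho$ as $\pi_1(B)$. Over a number field, the cohomology of a smooth projective variety is Hodge--Tate at each place above $\ell$, and the multiplicities of its weights are the Hodge numbers \cite{Fal88}.

\begin{thm}[{\cite[Theorem~2.3]{IZ}}]\label{thm:IZ}
Let $X$ be a smooth proper variety over a finitely generated field of characteristic zero. The identity component of the algebraic monodromy group of $H^\bullet_\et(X_{\overline F},\Q_\ell)$ has no unipotent algebraic quotient other than the trivial group.
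\end{thm}

The second criterion is classical. Its additive version is the main step in the proof of Theorem~\ref{thm:IZ}.

\begin{lem}\label{lem:abelian}
Let $F$ be a number field and let $c$ be an $\ell$-adic representation of $G_F$ with commutative image, unramified outside finitely many places. If $c$ is Hodge--Tate with all weights zero at every place above $\ell$, then $c$ has finite image.
\end{lem}

\begin{proof}
The inertia groups above $\ell$ have finite image by Sen's theorem \cite{Sen}. At a place $v$ of residue characteristic $p\neq\ell$, the image of inertia is a quotient of $\mathcal O_{F_v}^\times$. It is both virtually pro-$p$ and virtually pro-$\ell$, so it is finite. The inertia groups therefore generate a finite subgroup of the image of $c$. The quotient by this subgroup is a quotient of the narrow class group.
\end{proof}

\subsection{Realizations of abelian type}\label{ss:abtype}
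We say that a realization $V$ over $F$ is \emph{of abelian type} if the following holds. There are an abelian variety $A$ over a finitely generated extension $F'/F$, a finite direct sum $W$ of Tate twists of tensor powers of $H^1(A)$, and an injective morphism of Hodge structures $V\to W$. Moreover, for each $\ell$, the map $V_\ell\to W_\ell$ commutes with an open subgroup of $G_{F'}$.

Such a $V$ is the realization of an abelian motive, up to restriction to open subgroups. We use the following results.

\begin{enumerate}
\item[(R1)] Every morphism of Hodge structures between realizations of abelian type commutes with an open subgroup of the Galois group, and $\rG_\ell(V)^\circ\subset\MT(V)_{\Q_\ell}$ \cite{Del82}.
\item[(R2)] If $V$ is of abelian type, then $V_\ell$ is semisimple. For an abelian variety $A$, the commutant of $\rG_\ell(H^1(A))^\circ$ is spanned by the geometric endomorphisms of $A$ \cite{Fal83}.
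\item[(R3)] If two realizations of abelian type satisfy the Mumford--Tate conjecture, then so does their direct sum, and so does every object of the Tannakian category they generate \cite[Theorem~10.3]{Com}.
\item[(R4)] Over $\overline\Q_\ell$, the group $\rG_\ell(H^1(A))^\circ$ is generated by cocharacters whose weights on $H^1(A)$ belong to $\{0,1\}$ \cite[Theorem~5.10]{Pink}.
\end{enumerate}
Pink proves (R4) over number fields. The general case follows by specialization.

\subsection{The Kuga--Satake construction}
Let $V$ be a polarized Hodge structure of weight zero and of K3 type, and let $\Cl(V)$ be its Clifford algebra. The Hodge structure lifts to $\GSpin(V)$. Left multiplication then makes $\Cl(V)$ the first cohomology of an abelian variety $A$, and embeds $V$ in $\End(H^1(A))$ as a Hodge structure \cite{Del72}. By (R1), an open subgroup of the Galois group acts on $H^1(A)_\ell$ through $\GSpin(V)(\Q_\ell)$.

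\begin{lem}\label{lem:spin}
Let $\mu$ be a cocharacter of $\GSpin(V)$, over a field of characteristic zero, whose weights on $\Cl(V)$ belong to $\{0,1\}$. Then either $\mu$ acts trivially on $V$, or its weights on $V$ are $1,0,\dots,0,-1$.
\end{lem}

\begin{proof}
Write the weights on $V$ as $\pm a_1,\dots,\pm a_r$, with an extra zero if $\dim V$ is odd. The weights on $\Cl(V)$ are the numbers $a_0+\frac12\sum_i\pm a_i$, for a fixed $a_0$ and all choices of signs. Hence $\sum_i|a_i|\leq1$.
\end{proof}

The next proposition is essentially due to Tankeev \cite{Tan} and Andr\'e \cite{And96}. We include a proof, since their statements concern particular varieties.

\begin{prop}\label{prop:K3ab}
A realization of abelian type whose Hodge structure has weight zero and is of K3 type satisfies the Mumford--Tate conjecture.
\end{prop}

\begin{proof}
By (R1) we may discard the Hodge classes and assume that the Hodge structure $V$ is simple. Let $A$ be its Kuga--Satake variety. Again by (R1), we may assume that the Galois action on $V_\ell$ is induced by that on $H^1(A)_\ell$. Extend scalars to $\overline\Q_\ell$, and put $H=\rG_\ell(V)^\circ$ and $G=\MT(V)$. Then $H$ is a reductive subgroup of $G$.

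By Zarhin's theorem \cite{Zar}, we have $V=\bigoplus_\tau V_\tau$ and $G=\prod_\tau G_\tau$, where $\tau$ runs over the embeddings of the maximal totally real subfield of $\End_{\rm Hdg}(V)$. If $\End_{\rm Hdg}(V)$ is totally real, then $\dim V_\tau\geq3$ and $G_\tau=\SO(V_\tau)$. Otherwise $V_\tau=W_\tau\oplus W_\tau^\vee$ and $G_\tau=\GL(W_\tau)$.

Let $g\in\mathrm O(V)$ commute with $H$, and lift it to an element $\tilde g$ of the Clifford group. Its commutators with elements of $\rG_\ell(H^1(A))^\circ$ lie in $\{\pm1\}$, so they are trivial by connectedness. By (R2), $\tilde g$ commutes with $\MT(H^1(A))$. Hence $g$ commutes with $G$. Thus $H$ and $G$ have the same centralizer in $\mathrm O(V)$. Since $H$ is reductive, it follows that $H$ acts irreducibly and nontrivially on each $V_\tau$ in the first case, and on each $W_\tau$ in the second.

By (R4) and Lemma~\ref{lem:spin}, $H$ is generated by cocharacters with weights $1,0,\dots,0,-1$. Each of them lies in a single factor $G_\tau$. Therefore $H=\prod_\tau H_\tau$, where $H_\tau\subset G_\tau$ is connected, irreducible, and contains such a cocharacter. A connected irreducible subgroup of $\SO_m$ containing $\operatorname{diag}(t,1,\dots,1,t^{-1})$ for all $t$ is $\SO_m$. Likewise, a connected irreducible subgroup of $\GL_m$ containing $\operatorname{diag}(t,1,\dots,1)$ for all $t$ is $\GL_m$. Both facts follow from results of Kostant; see \cite[Theorems~1.1 and~1.2]{Katz}. Hence $H=G$.
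\end{proof}

\section{The constant Hodge classes}\label{sec:fixed}

\subsection{The monodromy group}\label{ss:setup}
Let $f\colon\cX\to S$ be a family as in the introduction, with nonconstant period map, and put $\VV=R^{2k}f_*\Q(k)$. A relatively ample class defines a polarization of $\VV$ through the Lefschetz decomposition. We may replace $S$ by a connected finite \'etale cover, so we assume that the Zariski closure $M$ of the monodromy group is connected. There is then an orthogonal decomposition of variations of Hodge structure
\begin{equation}\label{eq:dec}
\VV=\VV_0\oplus\TT,
\end{equation}
where $\VV_0$ is constant of type $(0,0)$ and the very general fiber $T$ of $\TT$ is a simple Hodge structure.

By the theorem of the fixed part \cite{Del71}, the monodromy invariants in $T$ form a constant Hodge substructure. Since the period map is nonconstant, they are zero. Thus $M\neq1$, and $\VV_0$ is the whole invariant part of $\VV$. The group $M$ is semisimple and is normal in the derived group of $\MT(T)$ \cite[Theorem~1]{And92}.

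\begin{lem}\label{lem:commutant}
Suppose that condition \textup{(a)} or \textup{(b)} of Definition~\ref{def:adm} holds. Then $\End_M(T)=E$ and $\dim_ET\geq3$.
\end{lem}

\begin{proof}
By \cite{Zar}, we have $\MT(T)=\Res_{E_0/\Q}G_0$. Here $G_0$ is a special orthogonal group if $E=E_0$, and a unitary group if $E$ is a CM field. Since $M\neq1$, the group $G_0$ is not a torus.

Suppose that $\dim_{E_0}T\neq4$. Then $\dim_ET\geq3$ and $G_0^{\rm der}$ is absolutely almost simple. Therefore $M=\Res_{E_0/\Q}G_0^{\rm der}$, and its commutant is $E$.

Suppose that $\dim_{E_0}T=4$. If $E=E_0$ and $M=\MT(T)$, the conclusion holds again. In every other case, $M$ is the restriction of scalars of a form of $\SL_2$ over $E_0$. The polarization is indefinite at exactly one real place of $E_0$, so $M(\R)$ has a single noncompact factor, namely $\SL_2(\R)$. The lifted period map takes values in an orbit of $M(\R)$, and hence has rank at most one. In that case both (a) and (b) fail.
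\end{proof}

\subsection{Frobenius slopes}
Fix $s\in S(\C)$ and put $X=\cX_s$. Choose a finitely generated field $F$ over which $f$, $s$ and the ample class are defined. Then $\VV_\ell$ is a lisse sheaf on $S_F$. The decomposition \eqref{eq:dec} is a decomposition of lisse sheaves on $S_F$, because the first summand consists of the geometric invariants and the second is its orthogonal complement. Let $V_0$ be the fiber of $\VV_0$ at $s$.

The use of Kronecker's theorem below goes back to Kisin--Wortmann \cite{KW}, who consider cohomology that is entirely of type $(k,k)$. In our situation only a summand has this type, and it is not known to be cut out by an algebraic projector.

\begin{prop}\label{prop:fixed}
The group $G_F$ acts on $V_{0,\ell}$ through a finite quotient.
\end{prop}

\begin{proof}
Spread the family out to $\cX\to\cS\to B$, where $B$ is a smooth integral $\Z[1/\ell]$-scheme with function field $F$, and $\cS\to B$ is smooth of relative dimension $d$ with geometrically connected fibers. After shrinking $B$, we may assume the following.
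\begin{enumerate}
\item[(i)] All fibers of $\cX\to\cS$ have the same Hodge numbers.
\item[(ii)] The decomposition \eqref{eq:dec} extends over $\cS$, and $\VV_{0,\ell}$ is the pullback of a lisse sheaf on $B$.
\item[(iii)] On every geometric fiber of $\cS\to B$, the algebraic monodromy group of $\VV_\ell$ is $M_{\Q_\ell}$.
\end{enumerate}
For (iii), recall that the geometric monodromy group is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. It therefore suffices that one finite \'etale cover have geometrically connected fibers, and this holds over a dense open subset; see also \cite[\S8.18]{Katz}.

Let $b\in B$ be a closed point whose residue field is a prime field $\F_p$. Let $P_b$ be the characteristic polynomial of Frobenius at $b$ on $V_{0,\ell}$.

\emph{Step 1: $P_b$ has rational coefficients.}
For a closed point $x\in\cS_b$, the characteristic polynomial of Frobenius on $\VV_{\ell,x}$ has rational coefficients by the Weil conjectures. Hence $L(\cS_b,\VV_\ell,t)\in\Q(t)$. By \cite[Theorem~3.3.1]{Del80}, the group $H^j_c(\cS_{\bar b},\VV_\ell)$ has weights at most $j$. By (iii) and the semisimplicity of $M$,
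\[
H^{2d}_c(\cS_{\bar b},\VV_\ell)\simeq V_{0,\ell}(-d),
\]
and this is pure of weight $2d$. Its Frobenius eigenvalues are therefore exactly the reciprocal poles of weight $2d$ of the $L$-function. They are permuted by $G_\Q$, which proves the assertion. It follows that the characteristic polynomial of Frobenius on $\TT_{\ell,x}$ also has rational coefficients.

Every Frobenius eigenvalue on $\VV_{\ell,x}$ has absolute value one at all archimedean places and is a unit away from $p$. By Kronecker's theorem, it is a root of unity as soon as all its conjugates are $p$-adic units.

\emph{Step 2: the roots of $P_b$ are $p$-adic units.}
Fix a $p$-adic valuation on $\overline\Q$ with $v(p)=1$. The \emph{slope} of an eigenvalue $\alpha$ at $x$ is $v(\alpha)/\deg x$. By Katz--Messing \cite{KM}, the slopes on $\VV_{\ell,x}$ are those of the crystalline cohomology of $\cX_x$ in degree $2k$, shifted by $-k$. The Newton polygon lies on or above the Hodge polygon and has the same endpoints \cite[Theorem~8.39]{BO}. By (i), the shifted Hodge slopes are $-1,0,\dots,0,1$. Consequently
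\begin{equation}\label{eq:slopes}
\text{the sum of the positive slopes on $\VV_{\ell,x}$ is at most $1$.}
\end{equation}
Both summands of \eqref{eq:dec} are orthogonal representations, so the slopes of each are symmetric about zero.

Suppose that some root of $P_b$ is not a unit. Then the sum of the positive valuations of its roots is nonzero. This sum is an integer, because $P_b\in\Q[t]$. Since $b$ has residue field $\F_p$, it is also the sum of the positive slopes on $\VV_{0,\ell,x}$, for every closed point $x\in\cS_b$. By \eqref{eq:slopes}, all slopes on $\TT_{\ell,x}$ vanish, for every such $x$.

By Step 1, the Frobenius eigenvalues on $\TT_{\ell,x}$ are then roots of unity. Their orders are bounded in terms of the rank. Chebotarev's theorem on $\cS_b$ shows that every element of the algebraic monodromy group of $\TT_\ell|_{\cS_b}$ is quasi-unipotent. This contradicts (iii), since $M$ is a nontrivial connected semisimple group acting faithfully on $T$.

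\emph{Step 3: conclusion.}
By Steps 1 and 2, the roots of $P_b$ are roots of unity of bounded order. The closed points of $B$ with prime residue field have density one, so their Frobenius classes are dense in $\pi_1(B)$ \cite[Chapter~9]{SerNX}. Hence $\rG_\ell(V_0)^\circ$ is unipotent. It is a quotient of the connected algebraic monodromy group of $X$, so it is trivial by Theorem~\ref{thm:IZ}.
\end{proof}

\section{The moving part}\label{sec:moving}

\subsection{Comparison with the Kuga--Satake family}\label{ss:compare}
Keep the notation of Section~\ref{sec:fixed}, and write $T_s$ for the fiber of $\TT$ at $s$. After a further finite \'etale cover of $S$, the Kuga--Satake construction gives an abelian scheme $A\to S$ with the following properties \cite[\S6]{Del72}. The fiber $A_s$ is the Kuga--Satake variety of $T_s$, the monodromy lies in $\operatorname{Spin}(T_s)$, and $\TT$ embeds in $\End(H^1(A/S))$ as a variation of Hodge structure.

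Enlarge $F$ so that $A$ is defined over $F$. The point $s$ gives a decomposition
\[
\pi_1(S_F)=\pi_1(S_{\overline F})\rtimes G_F .
\]
Fix $\ell$. After a finite extension of $F$, both factors act on $H^1(A_s)_\ell$ through $\GSpin(T_s)(\Q_\ell)$. We obtain two representations
\[
\rho,\rho'\colon\pi_1(S_F)\longrightarrow\mathrm O(T_{s,\ell}),
\]
the first from $\cX$ and the second from $A$. They agree on the normal subgroup $\pi_1(S_{\overline F})$. Therefore
\begin{equation}\label{eq:c}
c(\sigma)=\rho'(\sigma)^{-1}\rho(\sigma)
\end{equation}
commutes with $M$ for every $\sigma\in\pi_1(S_F)$, and depends only on the image of $\sigma$ in $G_F$.

\begin{prop}\label{prop:moving}
If $f$ is admissible, then $c$ is trivial on an open subgroup of $G_F$.
\end{prop}

\begin{proof}
Suppose first that (a) or (b) holds. By Lemma~\ref{lem:commutant}, the commutant of $M$ in $\End(T_{s,\ell})$ is the \'etale algebra $E_\ell=E\otimes\Q_\ell$. Both representations normalize it. Its automorphism group is finite, so after a finite extension of $F$ they commute with it. Then $c$ is a character $G_F\to E_\ell^\times$.

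Spread out $X$ and $A_s$ over a variety with function field $F$, and specialize as in \S\ref{ss:finite}. This preserves the Hodge numbers and the joint Galois image on $H^{2k}(X)_\ell\oplus H^1(A_s)_\ell$. To prove that $c$ has finite image, we may thus work over a number field.

Let $v$ be a place above $\ell$. Let $\mu$ be the Hodge--Tate cocharacter at $v$, with values in the joint algebraic monodromy group over $\C_\ell$. The maps $\rho$, $\rho'$ and $c$ extend to algebraic representations of that group. The cocharacter $\rho\circ\mu$ has at most two nonzero weights, because $H^{2k}(X)$ is of K3 type. The same holds for $\rho'\circ\mu$, by Lemma~\ref{lem:spin}.

Decompose
\[
T_s\otimes\C_\ell=\bigoplus_{\tau\colon E\to\C_\ell}T_\tau .
\]
On $T_\tau$, the cocharacter $c\circ\mu$ has a single weight $a_\tau$. The weights of $\rho\circ\mu$ on $T_\tau$ are those of $\rho'\circ\mu$, translated by $a_\tau$. The polarization puts $T_\tau$ in duality with $T_{\bar\tau}$, where $\bar\tau$ is the composite of $\tau$ with complex conjugation on $E$. Since $c$ is orthogonal, we have $a_{\bar\tau}=-a_\tau$.

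Suppose that $a_\tau\neq0$. Then $\tau\neq\bar\tau$, and $T_\tau\oplus T_{\bar\tau}$ has dimension at least six by Lemma~\ref{lem:commutant}. At least four weights of $\rho'\circ\mu$ on this space are zero. They give four nonzero weights of $\rho\circ\mu$, a contradiction. Hence all Hodge--Tate weights of $c$ vanish, and $c$ has finite image by Lemma~\ref{lem:abelian}.

Suppose now that (c) holds. As in \cite{Moo}, we use a fiber with an additional Hodge class. Since $h^{1,-1}=1$ and the period map is nonconstant, Green's density criterion \cite[Proposition~5.20]{Voi} applies to $\TT$. It gives a point $s'\in S(\C)$ and a nonzero Hodge class $t\in T_{s'}$. The assertion that $\rho=\rho'$ on an open subgroup of $\pi_1(S_F)$ does not depend on the base point. After enlarging $F$, we may therefore take $s=s'$.

The class $t$ is algebraic, so it is fixed by an open subgroup of $G_F$ acting through $\rho$. By (R1), the same holds for $\rho'$. For $\sigma$ in an open subgroup, $c(\sigma)$ thus fixes $t$, and hence is the identity on the span $U$ of the orbit $Mt$.

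The group $\MT(T_s)$ normalizes $M$ and fixes $t$, so $U$ is a Hodge substructure of $T_s$. The orthogonal projector onto $U$ is monodromy invariant and is a Hodge endomorphism at $s$. By the theorem of the fixed part, it is a Hodge endomorphism of every fiber. The very general fiber is simple, so $U=T_s$. This proves the proposition.
\end{proof}

\subsection{The Mumford--Tate and Tate conjectures}

\begin{thm}\label{thm:MT}
Let $X$ be a smooth projective variety over a finitely generated field which is admissible in degree $2k$. Then $H^{2k}(X)$ is of abelian type and satisfies the Mumford--Tate conjecture. Each of its $\ell$-adic realizations is semisimple.
\end{thm}

\begin{proof}
After enlarging the field, $X$ is the fiber at a rational point $s$ of an admissible family. By \eqref{eq:dec}, we have $H^{2k}(X)(k)=V_0\oplus T_s$. The first summand is of abelian type by Proposition~\ref{prop:fixed}. The second is of abelian type by Proposition~\ref{prop:moving}. Proposition~\ref{prop:K3ab} gives the Mumford--Tate conjecture for $H^{2k}(X)(k)$, and (R3) allows us to remove the Tate twist. Semisimplicity follows from (R2).
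\end{proof}

\begin{cor}\label{cor:total}
Let $X_1,\dots,X_r$ be smooth projective varieties over a finitely generated field, with no cohomology of odd degree. Suppose that, for all $i$ and $k$, either $H^{2k}(X_i)$ is of type $(k,k)$ or $X_i$ is admissible in degree $2k$. Then the total cohomology of $X_1\times\dots\times X_r$ satisfies the Mumford--Tate conjecture. In particular, the Hodge conjecture for this product is equivalent to the Tate conjecture for it over all finite extensions of the ground field.
\end{cor}

\begin{proof}
If $H^{2k}(X_i)$ is of type $(k,k)$, all Frobenius slopes on $H^{2k}(X_i)(k)$ vanish at the closed points of a suitable model, by \cite{KM} and \cite[Theorem~8.39]{BO}. Kronecker's theorem and Step 3 of the proof of Proposition~\ref{prop:fixed} show that the Galois action is finite. The other degrees are covered by Theorem~\ref{thm:MT}. Now apply (R3) and the K\"unneth formula.
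\end{proof}

\begin{cor}\label{cor:tate}
Let $X$ be a smooth projective geometrically uniruled fourfold over a finitely generated field, with $h^{3,1}=1$. Suppose that $X_\C$ is a fiber of a smooth projective family over a smooth connected base with nonconstant periods in degree four. Then the Mumford--Tate and Tate conjectures hold for $X$ in degree four.
\end{cor}

\begin{proof}
All fibers of the family are uniruled. They have $h^{4,0}=0$ and satisfy the Hodge conjecture \cite{CM}, so condition (c) holds. By Theorem~\ref{thm:MT}, the Tate classes are spanned by Hodge classes, and these are algebraic.
\end{proof}

The following example indicates what would be needed to treat all families with nonconstant periods.

\begin{ex}\label{ex:mazur}
Let $Z$ be a smooth projective threefold with $h^{1,0}=h^{2,0}=h^{3,0}=0$ and $h^{2,1}=1$. Let $\mathcal E_t$ be the Legendre family of elliptic curves. Then $H^4(Z\times\mathcal E_t)$ is of K3 type and has nonconstant periods, but (a) and (b) fail. Choose $t$ such that $\mathcal E_t$ is the intermediate Jacobian of $Z$. The Mumford--Tate conjecture for this fiber implies that $H^3(Z)(1)$ is of abelian type. This is a form of Mazur's question on phantom abelian varieties. It is known when $H^3(Z)$ is supported on a divisor \cite{ACV}, but not under a hypothesis on Hodge numbers alone.
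\end{ex}

\subsection{Frobenius semisimplicity and purity}
Let $K$ be a finite extension of $\Q_p$ with residue field $\F_q$. A Weil--Deligne representation of $K$ is \emph{pure of weight $w$} if the Frobenius eigenvalues on the $j$-th graded piece of its monodromy filtration are Weil $q$-numbers of weight $w+j$. The weight--monodromy conjecture asserts this for $H^w$ of a smooth projective variety.

\begin{thm}\label{thm:local}
Let $X$ be a smooth projective variety over $K$, and fix an embedding $\overline K\hookrightarrow\C$. Let $X_0$ be a model of $X$ over a finitely generated subfield $F_0\subset K$. Suppose that $H^w(X_0)$ is of abelian type, as is the case when $X$ is admissible in degree $w$. Then, for every prime $\ell$, the Weil--Deligne representation of $H^w_\et(X_{\overline K},\Q_\ell)$ is Frobenius semisimple and pure of weight $w$.
\end{thm}

\begin{proof}
Fix $\ell$, and choose $A$, $F'$ and $W$ as in \S\ref{ss:abtype}, with $W$ of weight $w$. After enlarging $F'$, the injection $H^w(X_0)_\ell\to W_\ell$ is $G_{F'}$-equivariant. Extend $A$ to an abelian scheme over a smooth $F_0$-variety with function field $F'$, and specialize to a closed point. We obtain an abelian variety $A_1$ over a finite extension $F_1/F_0$. The representation $H^w(X_0)_\ell$ of $G_{F_1}$ embeds in a sum of Tate twists of tensor powers of $H^1(A_1)_\ell$, all of weight $w$. It is a direct summand by (R2).

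Restrict to the Galois group of $KF_1$. The Weil--Deligne representation of $H^1(A_1)$ is Frobenius semisimple and pure of weight one. This follows from \cite[Expos\'e~IX]{SGA7} for $\ell\neq p$, and from \cite{CI} for $\ell=p$. Both properties pass to tensor products, Tate twists and direct summands. They can be checked after a finite extension of $K$, so the theorem follows.
\end{proof}

\section{Calabi--Yau threefolds with vanishing Yukawa coupling}\label{sec:CY}

\subsection{The associated abelian scheme}
Let $X$ be a Calabi--Yau threefold over a finitely generated field, and put $h=h^{2,1}$. Its deformations are unobstructed, and they are all projective because $h^{2,0}=0$. Hence $X_\C$ is the fiber at a point $s$ of a smooth projective family $f\colon\cX\to S$ which is versal at $s$, with $S$ smooth and connected. Put $\VV=R^3f_*\Q$.

Assume that $h\geq2$ and that the Yukawa coupling vanishes identically near $s$.

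\begin{lem}\label{lem:ball}
The algebra $E$ of endomorphisms of the local system $\VV$ is an imaginary quadratic field, and it acts by Hodge endomorphisms. Its eigenspaces on $\VV_\C$ are $\WW=H^{3,0}\oplus H^{2,1}$ and $\overline\WW$.
\end{lem}

\begin{proof}
By versality, the derivatives of $H^{3,0}$ span $H^{2,1}$ near $s$. The vanishing of the Yukawa coupling therefore says that the Kodaira--Spencer map $H^{2,1}\to H^{1,2}\otimes\Omega^1_S$ is zero. Thus $\WW=F^2$ is flat, and $\VV_\C=\WW\oplus\overline\WW$.

A polarizable complex variation of Hodge structure is a direct sum of variations whose underlying local systems are irreducible. On an irreducible local system, the Hodge grading is unique up to a shift \cite[Proposition~1.13]{Del87}. The summand of $\WW$ containing $H^{3,0}$ also contains its derivatives, so $\WW$ is irreducible. The Hodge numbers of $\WW$ and $\overline\WW$ are $(1,h)$ and $(h,1)$. Since $h\geq2$, these two local systems are not isomorphic. Hence $E\otimes\C=\C\times\C$, and complex conjugation exchanges the two factors.
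\end{proof}

We now use van Geemen's half twists \cite{vG}. Let $\iota\colon E\to\C$ be the embedding through which $E$ acts on $\WW$. Let $C$ be an elliptic curve with complex multiplication by $E$, normalized so that the $\iota$-eigenspace of $H^1(C)$ has type $(1,0)$. Put $\Psi=H^1(C)\otimes_EH^1(C)$ and
\[
\HH=\VV\otimes_E\Psi^{-1}.
\]
The $\iota$-eigenspace of $\HH$ has type $(1,0)$ with multiplicity one and type $(0,1)$ with multiplicity $h$. Thus $\HH=H^1(A/S)$ for an abelian scheme $A\to S$ on which $E$ acts up to isogeny. We have an isomorphism of variations of Hodge structure
\begin{equation}\label{eq:CY}
\VV\simeq\HH\otimes_E\Psi .
\end{equation}

\subsection{Comparison of the Galois actions}

\begin{thm}\label{thm:CY}
Under the assumptions above, the total cohomology of $X$ is of abelian type and satisfies the Mumford--Tate conjecture. Consequently Theorem~\ref{C} holds.
\end{thm}

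\begin{proof}
Choose a finitely generated field $F\supset\iota(E)$ over which $f$, $s$, $A$, $C$ and the actions of $E$ on $A$ and $C$ are defined. The two sides of \eqref{eq:CY} give representations $\rho$ and $\rho'$ of $\pi_1(S_F)$ which agree on the geometric fundamental group. By Lemma~\ref{lem:ball} and the argument of \S\ref{ss:compare}, they differ, after a finite extension of $F$, by a character $c\colon G_F\to(E\otimes\Q_\ell)^\times$. To show that $c$ has finite image, we may again specialize to a number field.

Fix a place above $\ell$. The Hodge--Tate decompositions of $H^1(A_s)$ and $H^1(C)$ are compatible with endomorphisms. Hence the weights of $\rho'$ on the two eigenspaces of $E$ are
\[
\{3,2^{(h)}\}\qquad\text{and}\qquad\{0,1^{(h)}\},
\]
where the exponent denotes multiplicity. Let $a$ and $a'$ be the weights of $c$ on these eigenspaces. Comparing with the Hodge numbers of $X$ gives an equality of multisets
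\[
\{3+a,\ (2+a)^{(h)},\ a',\ (1+a')^{(h)}\}=\{0,\ 1^{(h)},\ 2^{(h)},\ 3\}.
\]
Since $h\geq2$, both $2+a$ and $1+a'$ lie in $\{1,2\}$. The weight $3$ can then occur on the left only as $3+a$, and the weight $0$ only as $a'$. Thus $a=a'=0$. By Lemma~\ref{lem:abelian}, $c$ has finite image, so $H^3(X)$ is of abelian type.

The realization $(H^1(A_s)\otimes_EH^1(C))(1)$ is of abelian type and of K3 type. It satisfies the Mumford--Tate conjecture by Proposition~\ref{prop:K3ab}. So does $H^1(C)$, by the theory of complex multiplication. By \eqref{eq:CY}, $H^3(X)$ lies in the Tannakian category generated by these two realizations. It therefore satisfies the conjecture by (R3).

Finally, $H^1(X)=H^5(X)=0$, and the even cohomology of $X$ is spanned by algebraic classes. This proves the assertion for total cohomology. The remaining statements of Theorem~\ref{C} follow from (R2) and Theorem~\ref{thm:local}.
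\end{proof}

\begin{thebibliography}{SerMW}

\bibitem[ACV20]{ACV} J.~Achter, S.~Casalaina-Martin and C.~Vial, \emph{Distinguished models of intermediate Jacobians}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem[And92]{And92} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

\bibitem[And96]{And96} Y.~Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. \textbf{305} (1996).

\bibitem[BO78]{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[CI99]{CI} R.~Coleman and A.~Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. \textbf{97} (1999).

\bibitem[Com19]{Com} J.~Commelin, \emph{The Mumford--Tate conjecture for products of abelian varieties}, Algebr. Geom. \textbf{6} (2019).

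\bibitem[CM78]{CM} A.~Conte and J.~P.~Murre, \emph{The Hodge conjecture for fourfolds admitting a covering by rational curves}, Math. Ann. \textbf{238} (1978).

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[Del72]{Del72} P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. \textbf{15} (1972).

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Del82]{Del82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, in Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982.

\bibitem[Del87]{Del87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983). For finitely generated fields, see Chapter~VI of G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Vieweg, 1984.

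\bibitem[Fal88]{Fal88} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[FM21]{FM} E.~Fatighenti and G.~Mongardi, \emph{Fano varieties of K3-type and IHS manifolds}, Int. Math. Res. Not. (2021).

\bibitem[vG01]{vG} B.~van Geemen, \emph{Half twists of Hodge structures of CM-type}, J. Math. Soc. Japan \textbf{53} (2001).

\bibitem[SGA7]{SGA7} A.~Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique, I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[IZ26]{IZ} K.~Ito and H.~Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem[Kat90]{Katz} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem[KM74]{KM} N.~M.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).

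\bibitem[KW03]{KW} M.~Kisin and S.~Wortmann, \emph{A note on Artin motives}, Math. Res. Lett. \textbf{10} (2003).

\bibitem[Moo17]{Moo} B.~Moonen, \emph{On the Tate and Mumford--Tate conjectures in codimension $1$ for varieties with $h^{2,0}=1$}, Duke Math. J. \textbf{166} (2017).

\bibitem[Pin98]{Pink} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998).

\bibitem[Roh10]{Roh} J.~C.~Rohde, \emph{Maximal automorphisms of Calabi--Yau manifolds versus maximally unipotent monodromy}, Manuscripta Math. \textbf{131} (2010).

\bibitem[Sen73]{Sen} S.~Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. \textbf{97} (1973).

\bibitem[Ser97]{SerMW} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

\bibitem[Ser12]{SerNX} J.-P.~Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.

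\bibitem[TZ26]{TZ} Z.~Tang and H.~Zou, \emph{Algebraic monodromy groups and the Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2602.19835.

\bibitem[Tan95]{Tan} S.~G.~Tankeev, \emph{Surfaces of type K3 over number fields and the Mumford--Tate conjecture, II}, Izv. Math. \textbf{59} (1995).

\bibitem[Voi03]{Voi} C.~Voisin, \emph{Hodge theory and complex algebraic geometry, II}, Cambridge University Press, 2003.

\bibitem[Zar83]{Zar} Yu.~G.~Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. \textbf{341} (1983).

\end{thebibliography}
\end{document}
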